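\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\RR}{\mathcal R}
\newcommand{\hr}{\hat r}

\begin{document}

\title{Efficient $p$-groups and a question of Serre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked whether a finite $p$-group needs as few relations in the category of all groups as it does in the category of pro-$p$ groups. We prove that this is so for every quotient of a finitely generated free group by a term of its lower $p$-central series. We deduce that every finite group is a direct factor of an efficient finite group with the same number of generators, and that the number of efficient $d$-generator groups has the same growth type as the number of all $d$-generator finite groups. We also show that the finite quotients of a compact $p$-adic analytic group have discrete presentations with boundedly many relations.
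\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group. Write $d(G)$ for the least size of a generating set and $M(G)$ for the Schur multiplier. Let $r(G)$ be the least number of relations in a presentation of $G$, and let $\hr(G)$ be the corresponding number for profinite presentations. Then
\begin{equation}\label{ineq}
d(G)+d(M(G))\le \hr(G)\le r(G).
\end{equation}
A presentation with $d$ generators and $d+d(M(G))$ relations is \emph{efficient}, and so is a group that has one.

The number $\hr(G)$ can be computed from cohomology \cite{GrK,Lu1}. No such description of $r(G)$ is known, and Guralnick, Kantor, Kassabov and Lubotzky \cite{GKKL} single out the equality $r(G)=\hr(G)$ as a central open problem. For a $p$-group the first inequality in (\ref{ineq}) is an equality \cite[\S2]{GKKL}, both sides being the number $\dim H^2(G,\F_p)$ of pro-$p$ relations. In this case the problem is a question of Serre \cite[p.~34]{Se}. The related relation gap problem for infinite groups has recently been answered in the negative \cite{BBMN}.

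Equality has been verified for special families of $p$-groups and, by computation, for many small ones; see for example \cite{Ga,HNO}. We treat the universal examples. Let $F$ be free of rank $d$, let $p$ be a prime, and put
$$
\lambda_1=F,\qquad \lambda_{j+1}=\lambda_j^{\,p}[\lambda_j,F],\qquad P(d,c)=F/\lambda_{c+1}.
$$
Thus $P(d,c)$ is the largest $d$-generator $p$-group of $p$-class $c$, and every $d$-generator finite $p$-group is a quotient of some $P(d,c)$. Let $W_d(j)=\frac1j\sum_{i\mid j}\mu(i)d^{j/i}$.

\begin{theorem}\label{main}
For every prime $p$ and all $d,c\ge1$, the group $P=P(d,c)$ has an efficient presentation on $d$ generators. Consequently
$$
r(P)=\hr(P)=\dim H^2(P,\F_p)=\sum_{j=1}^{c+1}W_d(j).
$$
\end{theorem}

It is easy to write down this many relators defining $P(d,c)$ as a pro-$p$ group. The difficulty is to make the discrete group they define nilpotent. This would be automatic if the $n$th term of the lower central series of $F$ were the normal closure of the basic commutators of weight $n$. That is a question of Sims \cite{Si}, and to our knowledge it has been answered only in small weights (see \cite{JGS}). Our proof does not need it.

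Harlander \cite{Ha} proved that, for any finite group $G$, the group $G\times A$ is efficient for an elementary abelian $p$-group $A$ of sufficiently large rank. These groups need many generators, as is pointed out in \cite{GKKL}. In fact no new generators are necessary:

\begin{theorem}\label{factor}
Let $G$ be a finite group, let $d\ge\max\{2,d(G)\}$, and let $p$ be a prime not dividing $|G|$. For all sufficiently large $c$, the group $G\times P(d,c)$ has an efficient presentation on $d$ generators.
\end{theorem}

Cyclic groups are efficient, so we obtain:

\begin{corollary}
Every finite group $G$ is a direct factor of a finite group $E$ with $d(E)=d(G)$ for which both inequalities in {\rm(\ref{ineq})} are equalities.
\end{corollary}

In particular, the normal subgroups of $F$ that give efficient presentations form a base of neighborhoods of $1$ in the profinite topology. Efficient groups are also numerous. Lubotzky \cite{Lu2} showed that there are at most $x^{Cd\log x}$ groups of order at most $x$ having $d$ generators, for an absolute constant $C$.

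\begin{theorem}\label{count}
For every prime $p$ and every $d\ge2$ there is $\varepsilon>0$ such that, for all large $x$, at least $x^{\varepsilon\log x}$ pairwise nonisomorphic $p$-groups of order at most $x$ have efficient presentations on $d$ generators.
\end{theorem}

The groups above need many relations even as profinite groups. At the other extreme are the finite quotients of a $p$-adic analytic group, for which $\hr$ stays bounded. A different argument shows that $r$ stays bounded as well.

\begin{theorem}\label{analytic}
For every compact $p$-adic analytic group $G$ there is a constant $C(G)$ such that $r(Q)\le C(G)$ for every finite continuous quotient $Q$ of $G$.
\end{theorem}

These are partial answers. We do not decide whether $r(G)=\hr(G)$ for all finite groups, or for all finite $p$-groups, and we do not settle the conjectures on simple groups discussed in \cite{GKKL}.

The proof of Theorem \ref{main} uses an idea from \cite{Ha}: a relator that is invisible to cohomology can be multiplied into an indispensable relator already known to be central. We only require the latter to lie in the hypercenter, which lets us use the power relators of every weight at least $2$. We also move the generators into the hypercenter one at a time, which reduces the number of relators to be absorbed. An inequality for Lyndon words then shows that there are always enough power relators.

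In \S\ref{prelim} we collect facts about free groups and free Lie algebras. Theorem \ref{main} is proved in \S\ref{pres}, Theorem \ref{factor} in \S\ref{dp}, and Theorem \ref{count} in \S\ref{cq}. Theorem \ref{analytic} is proved in \S\ref{an}, which is independent of the others.

\section{Lie algebras and preliminaries}\label{prelim}

Throughout, $F$ is free on $x_1,\dots,x_d$, its lower central series is $(\gamma_j)$, and $[a,b]=a^{-1}b^{-1}ab$. Longer commutators are left-normed.

If $G=F/R$ is finite, the Schur--Hopf formula gives
\begin{equation}\label{hopf}
R/[R,F]\cong\Z^d\oplus M(G).
\end{equation}
Hence $\dim R/R^p[R,F]\le d+d(M(G))$, with equality if $G$ is a $p$-group. Since $R$ needs at least $d+d(M(G))$ normal generators, we have:

\begin{lemma}\label{test}
If $F/R$ is finite and $R$ is the normal closure of at most $\dim R/R^p[R,F]$ elements, then these elements give an efficient presentation of $F/R$.
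\end{lemma}

By the Magnus--Witt theorem, $\bigoplus_j\gamma_j/\gamma_{j+1}$ is the free Lie ring on $d$ generators. Thus
$$
L=\bigoplus_{j\ge1}L_j,\qquad L_j=\gamma_j/\gamma_j^p\gamma_{j+1},
$$
is the free Lie algebra over $\F_p$ on the images $X_i$ of the $x_i$. The dimension $W_d(j)$ of $L_j$ is the number of Lyndon words of length $j$ in $d$ letters \cite[Ch.~5]{Lo}.

\begin{lemma}\label{basis}
Let $B_1=\{x_1,\dots,x_d\}$, and for $2\le j\le n$ let $B_j\subset\gamma_j$ map bijectively onto a basis of $L_j$. Then the elements $b^{p^{n-j}}$, for $b\in B_j$ and $1\le j\le n$, give a basis of $\lambda_n/\lambda_{n+1}$.
\end{lemma}

\begin{proof}
By \cite[VIII.1.9]{HB}, the rule $(g_1,\dots,g_n)\mapsto g_1^{p^{n-1}}g_2^{p^{n-2}}\cdots g_n$ induces a bijection $L_1\times\dots\times L_n\to\lambda_n/\lambda_{n+1}$ whose restriction to $L_2\times\dots\times L_n$ is a homomorphism. This includes $p=2$. It remains to note that the $x_i^{p^{n-1}}$ are independent modulo $\gamma_2\lambda_{n+1}$, because $F/\gamma_2\lambda_{n+1}\cong(\Z/p^n)^d$.
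\end{proof}

For $1\le k\le d$, let $L^{(k)}$ be the subalgebra generated by $X_1,\dots,X_k$, and let $I^{(k)}$ be the ideal of $L^{(k)}$ generated by $X_k$. Then $L^{(k)}=I^{(k)}\oplus L^{(k-1)}$, where $L^{(0)}=0$. Therefore
\begin{equation}\label{flag}
L_j=\bigoplus_{k=1}^dI^{(k)}_j,\qquad I^{(k)}_{j+1}=\sum_{i=1}^k\,[I^{(k)}_j,X_i].
\end{equation}
Set
$$
a_k(j)=\dim I^{(k)}_j=W_k(j)-W_{k-1}(j),\qquad s_k(j)=a_k(j+1)-(k-1)a_k(j).
$$

\begin{lemma}\label{lyndon}
If $k,j\ge2$ then $s_k(j)\ge1$. For fixed $k\ge2$ we have $s_k(j)\sim k^j/j$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Use the alphabet $0<1<\dots<k-1$. Then $a_k(j)$ counts the Lyndon words of length $j$ that contain $0$, or equivalently that begin with $0$. If $u<v$ are Lyndon words then so is $uv$ \cite[Proposition 5.1.3]{Lo}. Appending a nonzero letter to one of these $a_k(j)$ words therefore gives a Lyndon word of length $j+1$ beginning with $0$. This produces $(k-1)a_k(j)$ distinct words. The Lyndon word $0^j1$ is not among them, since $0^j$ is not a Lyndon word when $j\ge2$.

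The second assertion follows from $a_k(j)\sim k^j/j$.
\end{proof}

We now choose bases consisting of commutators. Let $B_{k,1}=\{x_k\}$ and $B_{k,2}=\{[x_k,x_i]\mid i<k\}$. Suppose that $j\ge2$ and that $B_{k,j}\subset\gamma_j$ gives a basis of $I^{(k)}_j$. By (\ref{flag}), we can select $a_k(j+1)$ of the pairs
$$
(b,i),\qquad b\in B_{k,j},\quad 1\le i\le k,
$$
so that the corresponding commutators $[b,x_i]$ give a basis of $I^{(k)}_{j+1}$. Let $B_{k,j+1}$ consist of these commutators. Call the unselected pairs the \emph{surplus pairs of type $(k,j)$}. Their number is
\begin{equation}\label{surplus}
ka_k(j)-a_k(j+1)=a_k(j)-s_k(j).
\end{equation}
The set $B_{1,j}$ is empty for $j\ge2$, so surplus pairs occur only when $k,j\ge2$.

\begin{lemma}\label{rewrite}
Let $(b,i)$ be a surplus pair of type $(k,j)$, and let $c\ge j$. There is an element $t(b,i)$ of the subgroup generated by $B_{k,j+1}\cup\dots\cup B_{k,c+1}$ such that
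$$
\rho(b,i):=[b,x_i]\,t(b,i)\in\lambda_{c+2}.
$$
\end{lemma}

\begin{proof}
Let $F_k=\langle x_1,\dots,x_k\rangle$, let $\pi\colon F_k\to F_{k-1}$ be the retraction killing $x_k$, and let $K_l=\gamma_l(F_k)\cap\ker\pi$. The retraction induces a split surjection
$$
\gamma_l(F_k)/\gamma_{l+1}(F_k)\longrightarrow\gamma_l(F_{k-1})/\gamma_{l+1}(F_{k-1}).
$$
If $g$ represents an element of its kernel, then so does $g\pi(g)^{-1}\in K_l$, and the two classes agree. So the kernel is $K_l/K_{l+1}$. Since the surjection splits, $K_l/K_l^pK_{l+1}\cong I^{(k)}_l$, and this group is generated by $B_{k,l}\subset K_l$.

Use bars for images in the finite $p$-group $F/\lambda_{c+2}$. The abelian $p$-group $\bar K_l/\bar K_{l+1}$ is generated by $B_{k,l}$ modulo $p$th powers, and hence is generated by $B_{k,l}$. Also $\bar K_{c+2}=1$. Thus $\bar K_{j+1}$ is generated by the sets $B_{k,l}$ with $j<l\le c+1$. As $[b,x_i]\in K_{j+1}$, the lemma follows.
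\end{proof}

\section{The presentations}\label{pres}

Theorem \ref{main} is clear for $d=1$, so we assume from now on that $d\ge2$. We first decide which power relator is to carry each $\rho(b,i)$.

\begin{lemma}\label{match}
Let $k,j\ge2$, and write $a=a_k(j)$ and $s=s_k(j)$. There are an ordering $b_1,\dots,b_a$ of $B_{k,j}$ and an injective map $\phi$ from the surplus pairs of type $(k,j)$ to $B_{k,j}$ such that
\begin{enumerate}
\item[\rm(a)] $\phi(b,i)$ strictly precedes $b$, for every surplus pair $(b,i)$;
\item[\rm(b)] none of $b_1,\dots,b_{s-1}$ occurs in a surplus pair or lies in the image of $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order $B_{k,j}$ so that the number $n_m$ of surplus pairs with first entry $b_m$ is nondecreasing in $m$. By (\ref{surplus}), $\sum_m n_m=a-s$, so $n_1=\dots=n_s=0$. Since $s\ge1$ by Lemma \ref{lyndon}, we may consider the sequence $n_s,\dots,n_a$. It is nondecreasing, has $a-s+1$ terms and has sum $a-s$. Each of its initial segments therefore has average less than $1$, that is,
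$$
n_s+\dots+n_m\le m-s\qquad(s\le m\le a).
$$
List the surplus pairs according to the order of their first entries, and let $\phi$ send the $\nu$th pair to $b_{s-1+\nu}$. If this pair has first entry $b_m$, then $\nu\le m-s$, and so $s-1+\nu<m$. This proves (a), and (b) is clear.
\end{proof}

Fix $c\ge1$, and make these choices for all $2\le k\le d$ and $2\le j\le c$. For $b\in B_{k,j}$ with $j\le c$, put $\rho_b=\rho(b',i)$ if $b=\phi(b',i)$, and $\rho_b=1$ otherwise. Let $\RR$ consist of the following words, where $1\le k\le d$:
\begin{align}
&b && (b\in B_{k,c+1}),\label{R1}\\
&b^{\,p^{c+1-j}}\rho_b && (b\in B_{k,j},\ 1\le j\le c).\label{R2}
\end{align}
Every $\rho_b$ lies in $\lambda_{c+2}$. By Lemma \ref{basis} and (\ref{flag}),
\begin{equation}\label{isbasis}
\RR\text{ gives a basis of }\lambda_{c+1}/\lambda_{c+2}.
\end{equation}

\begin{proposition}\label{nilp}
The group $\Gamma=\langle x_1,\dots,x_d\mid\RR\rangle$ is nilpotent.
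\end{proposition}

\begin{proof}
Let $H$ be the union of the terms $Z_n(\Gamma)$, $n\ge1$, of the upper central series. It is a normal subgroup. If $[g,x_i]\in H$ for all $i$, then these $d$ commutators lie in a single $Z_n(\Gamma)$, and so $g\in Z_{n+1}(\Gamma)\le H$.

We prove that $x_k\in H$ by downward induction on $k$. Assume that $x_i\in H$ for all $i>k$. For such $i$ every commutator $[g,x_i]$ lies in $H$. Hence
\begin{equation}\label{crit}
g\in H\quad\text{whenever}\quad [g,x_i]\in H\ \text{ for all } i\le k.
\end{equation}

We claim that $B_{k,j}\subset H$ for $j=c+1,c,\dots,2$. For $j=c+1$ this holds by (\ref{R1}). Let $2\le j\le c$, assume the claim for larger $j$, and run through $B_{k,j}$ in the order of Lemma \ref{match}. Let $b\in B_{k,j}$, assume that all its predecessors lie in $H$, and let $i\le k$.

If $(b,i)$ is not a surplus pair, then $[b,x_i]\in B_{k,j+1}\subset H$. If it is a surplus pair, then (\ref{R2}) includes the relation
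$$
\phi(b,i)^{p^{c+1-j}}\,[b,x_i]\,t(b,i)=1.
$$
Here $\phi(b,i)\in H$ because it precedes $b$, and $t(b,i)\in H$ by Lemma \ref{rewrite} and the claim for larger $j$. So $[b,x_i]\in H$ in this case too. By (\ref{crit}), $b\in H$, and the claim is proved.

The case $j=2$ says that $[x_k,x_i]\in H$ for $i<k$. Since $[x_k,x_k]=1$, (\ref{crit}) gives $x_k\in H$. Finally, all $d$ generators lie in one $Z_n(\Gamma)$, so $\Gamma$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be the normal closure of $\RR$, so that $\Gamma=F/N$. The relators (\ref{R2}) with $j=1$ are the words $x_k^{p^c}$. Thus the nilpotent group $\Gamma$ is generated by finitely many $p$-elements, and is a finite $p$-group.

By (\ref{isbasis}), $\lambda_{c+1}=N\lambda_{c+2}$. So the normal subgroup $K=\lambda_{c+1}/N$ of $\Gamma$ satisfies $K=K^p[K,\Gamma]$. In a finite $p$-group this forces $K=1$. Hence $\Gamma=P(d,c)$. The presentation is efficient by (\ref{isbasis}) and Lemma \ref{test}, and $|\RR|=\sum_{j\le c+1}W_d(j)$.
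\end{proof}

For example, when $d=2$ and $c=3$ there is one surplus pair, and $P(2,3)$ is defined on generators $x,y$ by the eight relators
\begin{gather*}
x^{p^3},\quad y^{p^3},\quad [y,x]^{p^2},\quad [y,x,y]^p,\quad [y,x,x]^p\,[y,x,y,x]\,[y,x,x,y]^{-1},\\
[y,x,x,x],\quad [y,x,x,y],\quad [y,x,y,y].
\end{gather*}

For large $c$ many power relators are left unused. Taking $Y=\{b_1,\dots,b_{s-1}\}$ in Lemma \ref{match} for $(k,j)=(d,c)$, we obtain:

\begin{corollary}\label{spare}
For $c\ge2$ there is a set $Y\subset B_{d,c}$ of size $s_d(c)-1$ such that, for every $b\in Y$, the $d+1$ words $b^p,[b,x_1],\dots,[b,x_d]$ belong to $\RR$. These $(d+1)|Y|$ words are distinct, and $|Y|\sim d^c/c$ as $c\to\infty$.
\end{corollary}

\section{Direct products}\label{dp}

\begin{proof}[Proof of Theorem \ref{factor}]
Write $G=F/S$, and fix normal generators $w_1,\dots,w_e$ of $S$. Take $c\ge2$ so large that the set $Y$ of Corollary \ref{spare} satisfies
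$$
|Y|\ge d^2+e+d+d(M(G)).
$$
Put $P=P(d,c)$ and $R=S\cap\lambda_{c+1}$. Since $p\nmid|G|$, we have $S\lambda_{c+2}=F$ and $F/R\cong G\times P$. Moreover $M(G\times P)=M(G)\oplus M(P)$, and $M(G)$ has order prime to $p$. By (\ref{hopf}),
\begin{equation}\label{A}
A:=R/[R,F]\cong\Z^d\oplus M(G)\oplus M(P).
\end{equation}

Write $x_i=g_iy_i$ with $g_i\in\lambda_{c+2}$ and $y_i\in S$. Let $\theta$ be the endomorphism of $F$ with $\theta(x_i)=y_i$. Then $\theta(F)\le S$, and $\theta(f)\equiv f$ modulo $\lambda_{c+2}$ for all $f\in F$. Let $V$ consist of
\begin{enumerate}
\item[(i)] the commutators $[g_i,y_j]$, for $1\le i,j\le d$;
\item[(ii)] the words $w_l(g_1,\dots,g_d)$, for $1\le l\le e$;
\item[(iii)] the $p$th powers of $d+d(M(G))$ elements of $R$ that generate $A$ modulo its $p$-torsion subgroup.
\end{enumerate}
Then $V\subset S\cap\lambda_{c+2}$ and $|V|\le|Y|$. Choose distinct elements $b_v\in Y$ for $v\in V$.

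Start with the words $\theta(\RR)$. For each $v\in V$, replace $\theta([b_v,x_i])$ by $[\theta(b_v),x_i]$ for all $i$, and replace $\theta(b_v^p)$ by $\theta(b_v)^pv$. Call the resulting list $\RR'$. It is contained in $R$, and it agrees term by term with $\RR$ modulo $\lambda_{c+2}$. Let $N$ be its normal closure and let $\Gamma=F/N$. We will show that $N=R$.

In $\Gamma$ each $\theta(b_v)$ is central, and hence so is each $v$. Therefore all the words in $V\cup\theta(\RR)$ are trivial in $\bar\Gamma=\Gamma/Z(\Gamma)$. In $\bar\Gamma$, the $g_i$ satisfy the relations of $G$ by (ii), the $y_i$ satisfy the relations of $P$ by Theorem \ref{main}, and the two families commute by (i). So there is a homomorphism $G\times P\to\bar\Gamma$ sending $(x_iS,x_i\lambda_{c+1})$ to $g_iy_i=x_i$. It follows that $R$ has trivial image in $\bar\Gamma$, that is, $[R,F]\le N$.

It now suffices to show that $\RR'$ generates the finitely generated abelian group $A$, or equivalently that it generates $A/qA$ for every prime $q$.

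First let $q=p$. The natural map $A/pA\to\lambda_{c+1}/\lambda_{c+2}$ takes $\RR'$ to a basis, by (\ref{isbasis}). Both spaces have dimension $d+d(M(P))$, by (\ref{A}) and (\ref{hopf}). So $\RR'$ gives a basis of $A/pA$.

Next let $q\ne p$. The map $\theta$ induces a homomorphism $\lambda_{c+1}/[\lambda_{c+1},F]\to A$. The class of $b_v^p$ lies in $(\lambda_{c+1}\cap\gamma_2)/[\lambda_{c+1},F]=M(P)$, which is a $p$-group. Hence $\theta(b_v)^pv$ and $v$ have the same image in $A/qA$. The words $v$ in (iii) generate $A/qA$.

Thus $N=R$. Since $|\RR'|=\dim A/pA$, the presentation is efficient by Lemma~\ref{test}.
\end{proof}

\section{Central quotients}\label{cq}

\begin{proof}[Proof of Theorem \ref{count}]
Let $c\ge2$, let $Y$ be as in Corollary \ref{spare}, and put $m=|Y|$. Partition $Y$ into sets $Y_1$ and $Y_2$, with $u:=|Y_1|=\lfloor m/2\rfloor$. For each $b\in Y_1$ choose a word
$$
n_b=b\prod_{b'\in Y_2}(b')^{e(b,b')},\qquad 0\le e(b,b')<p.
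$$
Let $N$ be generated by $\lambda_{c+1}$ and the $n_b$. It is normal in $F$, as it lies between $\lambda_{c+1}$ and $\lambda_c$. By Lemma \ref{basis}, $Y$ is independent in $\lambda_c/\lambda_{c+1}$. Hence $|N:\lambda_{c+1}|=p^u$, and the $p^{u(m-u)}$ choices of exponents give distinct subgroups $N$.

For each $b\in Y_1$, remove the words $b^p,[b,x_1],\dots,[b,x_d]$ from $\RR$ and insert $n_b$. This leaves $|\RR|-du$ relators. In the group they define, the elements of $Y_2$ are central and have order dividing $p$. The relators $n_b$ then imply the same for $Y_1$. So the removed relators still hold, and the group defined is $F/N$ by Theorem \ref{main}.

The subgroup $N^*=N^p[N,F]$ lies between $\lambda_{c+2}$ and $\lambda_{c+1}$, and $N^*/\lambda_{c+2}$ is spanned by the $(d+1)u$ elements $n_b^p$ and $[n_b,x_i]$. By (\ref{isbasis}),
$$
\dim N/N^*\ge u+|\RR|-(d+1)u=|\RR|-du.
$$
Our presentation of $F/N$ is therefore efficient, by Lemma \ref{test}.

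Write $|P(d,c)|=p^{\ell(c)}$. A group of order at most $p^{\ell(c)}$ is isomorphic to $F/N$ for at most $p^{d\ell(c)}$ subgroups $N$. So we have found at least
$$
p^{\lfloor m^2/4\rfloor-d\ell(c)}
$$
isomorphism classes of efficient groups of order at most $p^{\ell(c)}$. By Lemma \ref{basis}, $\ell(c)=\sum_{j\le c}(c+1-j)W_d(j)=O(d^c/c)$, while $m\sim d^c/c$. Given a large $x$, choose $c$ with $p^{\ell(c)}\le x<p^{\ell(c+1)}$. Then $m\ge\delta\log x$ for a constant $\delta=\delta(d,p)>0$, and the theorem follows.
\end{proof}

\section{Analytic groups}\label{an}

Arithmetic groups with the congruence subgroup property have long been used to obtain bounded presentations of finite groups; see \cite{GKKL1}, where the use of Margulis' normal subgroup theorem is also noted. The next observation shows that, for counting relations, the normal subgroup theorem is enough. This lets us treat all forms of all simple groups at once.

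\begin{proposition}\label{cover}
Let $\Lambda$ be a group with a presentation on $n$ generators and $m$ relations. Suppose that every subgroup of finite index contains an element whose normal closure has finite index in $\Lambda$. Then every finite quotient $Q$ of $\Lambda$ satisfies
$$
r(Q)\le\hr(Q)+n+m+1.
$$
\end{proposition}

\begin{proof}
Choose such an element in the kernel of $\Lambda\to Q$ and add it as a relator. This gives a finite group $E$, with $n$ generators and $m+1$ relations, that maps onto $Q$.

Let $X$ be the tuple of generators of $E$, and let $\langle T\mid\mathcal S(T)\rangle$ be a profinite presentation of $Q$ with $\hr(Q)$ relations. In $Q$, write $T=\tau(X)$ and $X=\xi(T)$ for tuples of words $\tau$ and $\xi$. Then
$$
\langle X\mid \mathcal S(\tau(X)),\ X=\xi(\tau(X))\rangle
$$
is a profinite presentation of $Q$ with $\hr(Q)+n$ relations. As $E$ is finite, it is a quotient of the free profinite group on $X$. The images of these relators therefore normally generate the kernel of $E\to Q$. Write these images as ordinary words in $X$, and add them to the relators of $E$.
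\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
Call a profinite group \emph{bounded} if $r$ is bounded on its finite continuous quotients. Finite groups and $\Z_p$ are bounded. A presentation of a finite group has at least as many relations as generators, so the usual presentation of an extension gives
$$
r(Q)\le r(K)+r(Q/K)+r(K)\,r(Q/K)
$$
whenever $K$ is normal in a finite group $Q$. Hence an extension of bounded profinite groups is bounded.

We use induction on $\dim G$, the case $\dim G=0$ being trivial. The group $G$ has an open normal uniform pro-$p$ subgroup $U$ \cite[Corollary 8.34]{DDMS}, and it suffices to prove that $U$ is bounded. If $\dim G=1$ then $U\cong\Z_p$. Suppose that the $\Q_p$-Lie algebra of $G$ has a proper nonzero ideal. Its intersection with the Lie lattice of $U$ is a closed normal subgroup $N$ of $U$ \cite[Proposition 4.31]{DDMS}, and induction applies to $N$ and $U/N$.

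We may therefore assume that the Lie algebra is simple. It is then the Lie algebra of $\mathbf H(K)$, where $K$ is a finite extension of $\Q_p$ and $\mathbf H$ is an absolutely almost simple, simply connected $K$-group. Replacing $U$ by $U^{p^j}$ for large $j$, we may identify $U$ with a compact open subgroup of $\mathbf H(K)$.

Choose a number field $k$ with a place $v$ such that $k_v=K$. By a theorem of Borel and Harder \cite[Theorem B]{BH}, $\mathbf H$ is obtained by base change from a $k$-group, which we also call $\mathbf H$. This group is isotropic at almost all places. So there is a finite set $\Sigma$ of places, containing the archimedean ones but not $v$, with $\sum_{w\in\Sigma}\operatorname{rank}_{k_w}\mathbf H\ge2$. Let $\Lambda$ be the group of elements of $\mathbf H(k)$ that lie in $U$ at $v$ and are integral outside $\Sigma\cup\{v\}$, in some fixed matrix realization. It is a $\Sigma$-arithmetic group, and has the following properties:
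\begin{enumerate}
\item $\Lambda$ is dense in $U$, by strong approximation \cite[Theorem 7.12]{PR};
\item $\Lambda$ is finitely presented \cite[Theorem 5.11]{PR};
\item every normal subgroup of $\Lambda$ has finite index or lies in the finite center of $\mathbf H$ \cite[Ch.~VIII, Theorem (A)]{Ma}.
\end{enumerate}
By (1), $\Lambda$ is infinite and maps onto every finite continuous quotient $Q$ of $U$. By (2) and (3), Proposition \ref{cover} applies, so $r(Q)-\hr(Q)$ is bounded independently of $Q$.

Finally, let $e=\dim U$. The uniform group $U$ has a pro-$p$ presentation with $\binom e2$ relations, and each of its closed subgroups is topologically generated by $e$ elements \cite[Proposition 4.32 and Theorem 3.8]{DDMS}. Thus $\hr(Q)=\dim H^2(Q,\F_p)\le\binom e2+e$, and $U$ is bounded.
\end{proof}

\end{document}
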